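\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[font={footnotesize}]{caption}
\usepackage{natbib}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\Bin}{\mathrm{Bin}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Prophet Inequalities for Combinatorial Auctions\\ via Alternating Samples and Hidden Directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When $k$ identical units are allocated online to i.i.d.\ buyers, the optimal policy beats the ratio $1-k^ke^{-k}/k!$ given by the ex-ante relaxation, and differential equations of Hill--Kertz type quantify the gain. Much less is understood about combinatorial auctions, where buyers value bundles of $m$ different items. For subadditive buyers, Correa and Cristi [STOC 2023] obtained the ratio $1/6$ by a non-constructive fixed-point argument. To our knowledge, the best polynomial-time guarantee is $\Omega(1/\log\log m)$, and no upper bound below the single-item value $1/2$ is known.

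In this work, we give an explicit policy with ratio $1/4$ for subadditive buyers. With demand oracles, it attains $1/4-\varepsilon$ in expected polynomial time. We also prove that no policy has a ratio above $0.464$, so subadditive buyers are strictly harder than XOS buyers, for whom $1/2$ is attainable. Finally, we determine the optimal ratio for $n$ i.i.d.\ XOS buyers and $k$ copies of each item, for every $n\ge k$. It equals $\EE[\min\{k,\Bin(n,k/n)\}]/k$, and its worst case over $n$ is $1-k^ke^{-k}/k!$. Hence, for XOS buyers, the Hill--Kertz gain disappears entirely.
\end{abstract}

\section{Introduction}

A prophet inequality compares a decision-maker, who must act on each of $n$ independent random values as it arrives, with a prophet who sees all of them in advance. With one selection the optimal ratio is $1/2$ \citep{KS77}, and it rises to about $0.745$ for i.i.d.\ values \citep{HK82,Kertz86,CFHOV21}. With $k$ selections and i.i.d.\ values, rounding the \emph{ex-ante relaxation}, in which the capacity only has to hold in expectation, gives $1-k^ke^{-k}/k!$ \citep{Yan11}. \citet{BPV24} used a system of $k$ differential equations to show that the optimal policy does considerably better for large $n$, for instance $0.829$ instead of $0.729$ when $k=2$. They applied this to the sequential assignment problem of \citet{DLR72}, in which the items are no longer identical. The ratio $1-1/e$ can also be beaten for general i.i.d.\ unit-demand buyers \citep{Yan25}.

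The general version of these problems is the \emph{online combinatorial auction}. There are $m$ items, each arriving buyer has a random valuation over bundles, and the policy must allocate a bundle immediately. For XOS valuations the optimal ratio is $1/2$ \citep{FGL15}, and $1-1/e$ is attainable when the buyers are i.i.d.\ or arrive in random order \citep{EHKS18}. For the larger class of subadditive valuations, the guarantee was improved from $\Omega(1/\log m)$ \citep{FGL15} to $\Omega(1/\log\log m)$ \citep{DKL20}, and then to $1/6$ by \citet{CC23}. The last result rests on Kakutani's fixed-point theorem and does not give an efficient algorithm.

To our knowledge, three basic issues have remained open. One is whether a constant ratio for subadditive buyers can be achieved in polynomial time. Another is whether these buyers are any harder than a single item. The third is whether the i.i.d.\ gain over the relaxation survives for XOS buyers. They are all part of one question: \emph{How much of the theory of selecting identical units extends to buyers who value bundles?} We settle the three issues.

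\subsection{Our Contributions and Techniques}

Our first result is an online rounding scheme for subadditive buyers. The other two follow from a family of hard instances on which the prophet essentially attains the value of the relaxation. Table~\ref{tab:summary} summarizes them.

\medskip
\noindent{\bf An Efficient Policy for Subadditive Buyers.} In Section~\ref{sec:LB} we prove that a fraction $1/4$ of the ex-ante relaxation can be collected online (Theorem~\ref{thm:main}). Each buyer requests a random bundle, as prescribed by the relaxation, and we decide which of the requested items to grant. The decision uses only samples of the requests and never looks at a valuation.

A subadditive buyer may lose half of its value by missing a single item, so it does not suffice to grant each item with good probability. We show instead that four suitably coupled runs of the policy \emph{always} cover the requested bundle. The policy runs the real buyers against a simulated copy of them, and for each item the two sequences take turns to bid. Bids are defined by a recursion on fresh samples. Because the sequences alternate, this recursion is dominated by a branching process of mean at most one. It therefore terminates, and no fixed-point theorem is needed.

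\medskip
\noindent{\bf A Tight Formula for I.I.D.\ XOS Buyers.} In Section~\ref{sec:xos} we show that the optimal ratio for $n$ i.i.d.\ XOS buyers and $k$ copies of each item is exactly
\[
\frac1k\,\EE\big[\min\{k,\Bin(n,k/n)\}\big]=1-\binom nk\Big(\frac kn\Big)^k\Big(1-\frac kn\Big)^{n-k+1}
\]
(Theorem~\ref{thm:xos}). The lower bound is standard, and the contribution is the matching upper bound, which holds for policies of unlimited computational power. The items are the points of a high-dimensional grid, and each buyer accepts a slab in any one of many random directions. In hindsight there is a direction in which the slabs fit together perfectly. A policy, on the other hand, almost never gets to use the same direction twice.

\medskip
\noindent{\bf Separating Subadditive from XOS Buyers.} In Section~\ref{sec:UB} we add one subadditive buyer to this instance, and we prove that no policy has a ratio above $(1-e^{-2})/(2-e^{-2})<0.464$ (Theorem~\ref{thm:UB}). We do not determine the exact constant for subadditive buyers.

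\begin{table}[h!]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Setting ($k=1$) & Known guarantee & Known upper bound & This work\\
\hline\hline
Subadditive & $1/6$ & $1/2$ & between $1/4$ and $0.464$\\
\hline
Subadditive, polynomial time & $\Omega(1/\log\log m)$ & $1/2$ & at least $1/4-\varepsilon$\\
\hline
XOS, i.i.d. & $1-1/e$ & $0.703$ & exactly $1-1/e$\\
\hline
\end{tabular}
\caption{The known guarantees are due to \citet{CC23}, \citet{DKL20} and \citet{EHKS18}, respectively. The bound $0.703$ is due to \citet{HSY22} and holds already for unit-demand buyers.}
\label{tab:summary}
\end{table}

\subsection{Related Work}

The closest work is that of \citet{CC23}. We take from them the idea of attaching random scores to items and exchanging the real scores with sampled ones, which builds on the single-sample inequality of \citet{RWW20}. Bidding an independent copy of the price vector is a device of \citet{FFGL13}. \citet{Feige09} gave an \emph{offline} rounding for subadditive buyers with ratio $1/2$. It is also oblivious to the valuations, and it also relies on a branching process dying out. Our warm-up in Section~\ref{sec:warmup} combines these ideas. The alternation that yields $1/4$ is the further ingredient. The resulting scheme can be viewed as an online contention resolution scheme \citep{FSZ16} for subadditive objectives.

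Slabs in a grid appear in the integrality gap examples of \citet{Feige09}. Instances in which the prophet picks, in hindsight, one of many rarely successful structures appear in \citet{KW12}. The upper bounds $1-1/e$ for XOS and $1/2$ for subadditive buyers of \citet{DNS10} concern offline algorithms with polynomial communication, whereas ours are unconditional.

For identical units, \citet{JMZ23} express tight ratios through linear programs and compare the prophet with the ex-ante benchmark. Recently, \citet{PT26} extended the Hill and Kertz constant to order selection, and \citet{DFM26} found the optimal ratio for unweighted online stochastic matching.

\section{Preliminaries}\label{sec:prelim}

An instance has a set $M$ of $m$ items with $k$ copies each, and $n$ buyers who arrive in the order $1,\ldots,n$. We take $k=1$ everywhere except in Section~\ref{sec:xos}. Buyer $t$ has a monotone valuation $v_t:2^M\to\RR_+$ with $v_t(\emptyset)=0$. The valuations are independent, with known distributions of finite support. A policy observes $v_t$ and irrevocably allocates a set $A_t\subseteq M$, using each item at most $k$ times in total. Its welfare is $\sum_t v_t(A_t)$. We write $\OPT$ for the expected optimal welfare in hindsight. The \emph{optimal ratio} of a class of instances is the infimum, over the class, of the best expected welfare of a policy divided by $\OPT$.

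A valuation is \emph{subadditive} if $v(A\cup A')\le v(A)+v(A')$ for all $A,A'$. It is \emph{XOS} if it is a maximum of non-negative additive functions. Every XOS valuation is subadditive. A \emph{demand oracle} receives item prices and returns a set maximizing value minus price, together with its value.

A \emph{request rule} assigns to each buyer a random set $B_t$, which depends only on $v_t$ and on private randomness. Let $x_{tj}=\Pr[j\in B_t]$, and call $\sum_t x_{tj}$ the \emph{load} of item $j$. The ex-ante relaxation is
\[
\LP=\max\Big\{\sum_{t=1}^n\EE[v_t(B_t)]\;:\;\text{request rules in which every load is at most }k\Big\}.
\]
We have $\OPT\le\LP$, because buyer $t$ can sample the other valuations and request its own bundle in an optimal allocation. The relaxation is a configuration linear program, and the separation problem of its dual is a demand query. Thus, when the supports are listed and demand oracles are available, the ellipsoid method finds an optimal rule of polynomial size in polynomial time (see \citealp{DNS10}).

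Our guarantees for subadditive buyers come from one observation. Suppose that $A^1,\ldots,A^r$ are random sets, each distributed as $A$, whose union contains a fixed set $B$ almost surely. Then every subadditive valuation satisfies
\begin{equation}\label{eq:cover}
\EE[v(A)]=\frac1r\,\EE\Big[\sum_{i=1}^r v(A^i)\Big]\ge\frac{v(B)}{r}.
\end{equation}

\section{Lower Bound on the Ratio for Subadditive Buyers}\label{sec:LB}

This section is devoted to our main result.

\begin{theorem}\label{thm:main}
Every instance with subadditive buyers has a policy with expected welfare at least $\LP/4\ge\OPT/4$. Given demand oracles and $\varepsilon\in(0,1)$, expected welfare at least $(1-\varepsilon)\LP/4$ can be achieved in expected time polynomial in the size of the instance and $1/\varepsilon$.
\end{theorem}

We derive it from the following rounding statement, in which the procedure has no access to valuations.

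\begin{proposition}\label{prop:round}
Let $B_1,\ldots,B_n$ be independent random subsets of $M$ with all loads at most one. There is an online procedure that observes $B_t$ at time $t$ and outputs pairwise disjoint sets $A_t\subseteq B_t$ such that
\[
\EE[v(A_t)\mid B_t=B]\ge v(B)/4
\]
for every $t$, every $B$ in the support of $B_t$, and every subadditive valuation $v$. The procedure only needs independent samples of the sets $B_t$. If all loads are at most $1-\varepsilon$, it samples or inspects $O(n^2m/\varepsilon)$ sets in expectation.
\end{proposition}

Section~\ref{sec:warmup} presents a simpler procedure with ratio $1/6$ and explains what prevents a better bound. The proofs of Proposition~\ref{prop:round} and Theorem~\ref{thm:main} are in Section~\ref{sec:analysis}.

\subsection{Warm-Up: An Explicit Ratio of $1/6$}\label{sec:warmup}

Assume that all loads are at most $1-\varepsilon$. A \emph{sample} $\omega$ consists, for each buyer $s$, of a copy $B_s(\omega)$ of $B_s$ and of a further sample $\omega_s$, all independent. Define
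\[
q_j(\omega)=\max\{1+q_j(\omega_s)\;:\; j\in B_s(\omega)\},
\]
with $\max\emptyset=0$. This is the height of a Galton--Watson tree whose mean offspring is the load of $j$. It is therefore finite almost surely, and evaluating it takes at most $1/\varepsilon$ calls in expectation.

Draw a sample $\omega'$ in advance, and attach a fresh sample $\omega_s$ to each real buyer $s$. Give item $j$ to the first buyer $s$ who requests it and has $q_j(\omega_s)\ge q_j(\omega')$.

To analyze this rule, fix $t$ and condition on $B_t=B$. Let $\omega$ be the sample formed by the real requests and their attached samples, with the entry of buyer $t$ replaced by an independent copy. Suppose that $j\in B$ and
\[
q_j(\omega_t)\ge q_j(\omega')\ge q_j(\omega).
\]
Every other buyer $s$ who requests $j$ has $q_j(\omega_s)<q_j(\omega)\le q_j(\omega')$, so buyer $t$ receives $j$. The samples $\omega_t,\omega',\omega$ are i.i.d., and each item satisfies the display for at least one of their six permutations. By \eqref{eq:cover}, buyer $t$ obtains at least $v(B)/6$ in expectation. This holds for every arrival order, even an adaptive one.

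To get four sets instead of six, one would like to separate two comparisons. Exchanging $\omega$ with $\omega'$ makes the item available in one of two runs. Exchanging the pair $(\omega,\omega')$ with a second pair makes the bid high enough in one of two runs. However, a bid must then beat the maximum of \emph{two} samples. This doubles the mean offspring, and the recursion need not terminate. We avoid the doubling by letting only one of the two samples bid at each time.

\subsection{Main Analysis}\label{sec:analysis}

The proof has three steps. We define bids and prices, then we define the procedure and check that it is feasible, and finally we construct the four coupled runs.

\medskip
\noindent{\bf First step: Markets, bids and prices.}
A \emph{market} $\omega$ consists of a fair bit $\sigma(\omega)$ and, for each buyer $s\in[n]$ and each \emph{side} $a\in\{0,1\}$, a copy $B^a_s(\omega)$ of $B_s$ and a further market $\omega^a_s$. All these objects are independent. Formally, a market is an infinite $2n$-ary tree with i.i.d.\ data at the nodes.

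Fix an item $j$. The \emph{bid} of buyer $s$ on side $a$ is
\[
b_j(\omega,s,a)=
\begin{cases}
1+p_j(\omega^a_s,s) & \text{if } j\in B^a_s(\omega),\\
0 & \text{otherwise.}
\end{cases}
\]
The \emph{price} $p_j(\omega,t)$ is computed by the following routine, which maintains a \emph{turn} $\tau$ and a \emph{level} $h$.
\begin{enumerate}[itemsep=0pt]
\item Set $(\tau,h)=(\sigma(\omega),0)$.
\item For $s=1,\ldots,t-1$, evaluate $b=b_j(\omega,s,\tau)$. If $b>h$, replace $(\tau,h)$ by $(1-\tau,b)$.
\item Evaluate $b_j(\omega,s,1)$ for $s=t+1,\ldots,n$. Return the maximum of $h$ and these bids.
\end{enumerate}
In Step~2, only the side whose turn it is may bid, and a successful bid passes the turn to the other side. Let $\tau_j(\omega,t)$ be the turn at the end of Step~2. The next lemma is proved in Section~\ref{sec:termination}.

\begin{lemma}\label{lem:termination}
If the load of $j$ is at most one, the evaluation of $p_j(\omega,t)$ terminates almost surely. If the load is at most $1-\varepsilon$, the expected number of calls to the routine is at most $1/\varepsilon$.
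\end{lemma}

The tree has countably many nodes, so almost surely all bids and prices at all nodes are well defined.

\medskip
\noindent{\bf Second step: The procedure.}
The procedure works with a market $\omega$ in which $B^0_s(\omega)=B_s$ is the real request of buyer $s$. Everything else is sampled when it is first needed and then stored, so all items use the same tree. At time $t$ the procedure outputs
\begin{equation}\label{eq:At}
A_t=\big\{j\in B_t\;:\;\tau_j(\omega,t)=0\ \text{ and }\ p_j(\omega^0_t,t)\ge p_j(\omega,t)\big\}.
\end{equation}
The routine for $p_j(\omega,t)$ reads $B^0_s(\omega)$ only for $s<t$. Hence the procedure is online.

\begin{lemma}\label{lem:disjoint}
The sets $A_1,\ldots,A_n$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Let $j\in A_t$ and $b=b_j(\omega,t,0)$. By \eqref{eq:At}, we have $b=1+p_j(\omega^0_t,t)>p_j(\omega,t)$. Fix $t'>t$ and follow Step~2 in the evaluation of $p_j(\omega,t')$. Its first $t-1$ iterations are the same as for $p_j(\omega,t)$. After them the turn is $0$ and the level is at most $p_j(\omega,t)<b$, so iteration $t$ sets $(\tau,h)=(1,b)$. By Step~3, every $s>t$ satisfies $b_j(\omega,s,1)\le p_j(\omega,t)<b$. Thus the state never changes again. We get $\tau_j(\omega,t')=1$, and so $j\notin A_{t'}$.
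\end{proof}

\noindent{\bf Third step: Four coupled runs.}
Fix $t$ and $B$. For two markets $\omega,\omega'$, let
\[
A(\omega,\omega')=\big\{j\in B\;:\;\tau_j(\omega,t)=0\ \text{ and }\ p_j(\omega',t)\ge p_j(\omega,t)\big\}.
\]
The quantities $\tau_j(\omega,t)$ and $p_j(\omega,t)$ involve neither $B^0_t(\omega)$ nor $\omega^0_t$. Therefore, conditionally on $B_t=B$, the set $A_t$ is distributed as $A(\omega,\omega')$ for two independent markets.

Let $\bar\omega$ be obtained from $\omega$ by flipping $\sigma(\omega)$ and exchanging $(B^0_s(\omega),\omega^0_s)$ with $(B^1_s(\omega),\omega^1_s)$ for every $s<t$. The market $\bar\omega$ has the same distribution as $\omega$. Define $\bar\omega'$ from $\omega'$ in the same way.

\begin{lemma}\label{lem:cover}
Almost surely, $B=A(\omega,\omega')\cup A(\bar\omega,\omega')\cup A(\omega',\omega)\cup A(\bar\omega',\omega)$.
\end{lemma}

\begin{proof}
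For $s<t$ we have $b_j(\bar\omega,s,1-a)=b_j(\omega,s,a)$. The routines on $\omega$ and $\bar\omega$ start with opposite turns and equal levels. By induction on $s$, they evaluate equal bids in Step~2 and keep opposite turns and equal levels. The bids in Step~3 are the same in both markets. Hence, for every item $j$,
\[
p_j(\bar\omega,t)=p_j(\omega,t)\qquad\text{and}\qquad\tau_j(\bar\omega,t)=1-\tau_j(\omega,t).
\]
It follows that
\[
A(\omega,\omega')\cup A(\bar\omega,\omega')=\{j\in B: p_j(\omega',t)\ge p_j(\omega,t)\}.
\]
By symmetry, the union of the other two sets is $\{j\in B: p_j(\omega,t)\ge p_j(\omega',t)\}$. Every $j\in B$ satisfies one of the two inequalities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:round}]
The procedure is well defined by Lemma~\ref{lem:termination} and feasible by Lemma~\ref{lem:disjoint}. Each of the four sets in Lemma~\ref{lem:cover} is the value of $A(\cdot,\cdot)$ at a pair of independent markets. So each has the conditional distribution of $A_t$, and \eqref{eq:cover} gives the guarantee. The procedure evaluates at most $2nm$ prices. If the loads are at most $1-\varepsilon$, each evaluation makes at most $1/\varepsilon$ calls in expectation, and each call inspects fewer than $n$ sets.
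\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:round} to an optimal request rule. The set $A_t$ depends on $v_t$ only through $B_t$, so $\EE[v_t(A_t)\mid v_t,B_t]\ge v_t(B_t)/4$. Taking expectations and summing over $t$ gives welfare at least $\LP/4$.

For the second statement, compute the rule as in Section~\ref{sec:prelim}, and replace each request by $\emptyset$ independently with probability $\varepsilon$. The new rule has value $(1-\varepsilon)\LP$ and loads at most $1-\varepsilon$, so the procedure runs in expected polynomial time.
\end{proof}

\subsection{Analysis of the Recursion and Proof of Lemma~\ref{lem:termination}}\label{sec:termination}

\begin{proof}[Proof of Lemma~\ref{lem:termination}]
During the evaluation of $p_j(\omega,t)$, the routine is called at most once at each node of the tree. Consider a node $\nu$, a buyer $s$ and a side $a$. Let $E_a$ be the event that the routine is called at $\nu$ and that this call goes on to inspect $B^a_s(\nu)$. The event $E_a$ is determined by data read before that inspection, so it is independent of $B^a_s(\nu)$. Moreover, $E_0$ and $E_1$ are disjoint, because a call inspects at most one side for each buyer. A call at the child $\nu^a_s$ is made exactly when $E_a$ occurs and $j\in B^a_s(\nu)$. Therefore
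\begin{equation}\label{eq:children}
\Pr[\text{call at }\nu^0_s]+\Pr[\text{call at }\nu^1_s]=x_{sj}\big(\Pr[E_0]+\Pr[E_1]\big)\le x_{sj}\,\Pr[\text{call at }\nu].
\end{equation}

Let $N_d$ be the number of calls started at depth $d$. If the load of $j$ is at most $1-\varepsilon$, summing \eqref{eq:children} over $s$ and over the nodes at depth $d$ gives $\EE[N_{d+1}]\le(1-\varepsilon)\EE[N_d]$. Hence $\sum_d\EE[N_d]\le1/\varepsilon$.

Now suppose only that the load is at most one. If it is zero, there are no recursive calls. Otherwise, let $\xi$ be the smallest positive value among $x_{1j},\ldots,x_{nj}$. Almost surely, every call at positive depth computes a price for a buyer $r$ with $x_{rj}\ge\xi$, and such a call inspects no set of buyer $r$. We may therefore sum \eqref{eq:children} over $s\ne r$ only, and obtain $\EE[N_{d+1}]\le(1-\xi)\EE[N_d]$ for $d\ge1$. So the total number of calls is finite almost surely, and the evaluation terminates.
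\end{proof}

\section{A Tight Prophet Inequality for I.I.D.\ XOS Buyers}\label{sec:xos}

We now turn to i.i.d.\ buyers and $k$ copies of each item. At no extra cost, we allow the policy to see $N$ buyers while the prophet sees $n$. The usual prophet inequality is the case $N=n$.

\begin{theorem}\label{thm:xos}
Let $n\ge k\ge1$ and $N\ge1$. For i.i.d.\ XOS buyers and $k$ copies of each item, the optimal ratio of a policy with $N$ buyers against a prophet with $n$ buyers is
\[
\rho=\frac1k\,\EE\big[\min\{k,\Bin(N,k/n)\}\big].
\]
\end{theorem}

For $N=n$, the closed form in the introduction is de Moivre's formula for the mean absolute deviation of a binomial variable. The variable $\Bin(n,k/n)$ converges to a Poisson variable of mean $k$ and is dominated by it in the convex order. So the infimum of $\rho$ over $n$ is $1-k^ke^{-k}/k!$, which Table~\ref{tab:k} compares with the single-item guarantees.

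For $k=1$ we have $\rho=1-(1-1/n)^N$. To collect a fraction $1-\varepsilon$ of the prophet's welfare, a policy therefore needs $N/n=\Theta(\log(1/\varepsilon))$ in the worst case. For a single item the answer is $\Theta(\log\log(1/\varepsilon))$ \citep{BCDV24}.

\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$k$ & 1 & 2 & 3 & 4 & 5\\
\hline\hline
One item, lower bound of \citet{BPV24} & 0.7454 & 0.8293 & 0.8648 & 0.8875 & 0.9035\\
\hline
XOS buyers, exact ratio (Theorem~\ref{thm:xos}) & 0.6321 & 0.7293 & 0.7760 & 0.8046 & 0.8245\\
\hline
\end{tabular}
\caption{Ratios for i.i.d.\ buyers and $k$ copies of each item, as $n\to\infty$.}
\label{tab:k}
\end{table}

We first describe the hard instance. Fix $\varepsilon\in(0,1)$ and a large integer $D$. The items are the points of $\Omega=\ZZ_n^D$, and $|A|$ denotes the fraction of the points of $\Omega$ that lie in $A$. For a \emph{direction} $a\in[D]$ and a \emph{color} $c\in\ZZ_n$, define the \emph{slab}
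\[
S_{a,c}=\big\{z\in\Omega\;:\;z_a\in\{c,c+1,\ldots,c+k-1\}\big\},
\]
so that $|S_{a,c}|=k/n$. For a \emph{grid buyer}, each direction $a$ is independently \emph{open} with probability $\varepsilon$, and it receives an independent uniform color $c_a$. The buyer has the XOS valuation
\[
v(A)=\max\big\{|A\cap S_{a,c_a}|\;:\;a\text{ is open}\big\},
\]
with $\max\emptyset=0$.

\begin{lemma}\label{lem:grid}
If $D$ is large enough in terms of $n$ and $\varepsilon$, the following holds:
\begin{enumerate}[itemsep=0pt,label=\normalfont(\roman*)]
\item With probability at least $1-\varepsilon$, there is a feasible allocation that gives each of $n$ grid buyers one of its open slabs. Its welfare is $k$.\label{grid:prophet}
\item Suppose that $N$ grid buyers arrive, and that at most one open direction of each buyer is marked before the next buyer is revealed. With probability at least $1-N^2\varepsilon$, the marked directions are distinct.\label{grid:online}
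\end{enumerate}
\end{lemma}

\begin{proof}
Call a direction \emph{perfect} if it is open for all $n$ buyers and their colors in it are distinct. The directions are perfect independently, each with probability $\varepsilon^n n!/n^n>0$. For large $D$, some direction is thus perfect with probability at least $1-\varepsilon$. The $n$ slabs in that direction cover every item exactly $k$ times, which proves \ref{grid:prophet}.

For $s<t$, the direction marked for buyer $s$ is independent of buyer $t$, so it is open for $t$ with probability $\varepsilon$. A union bound over the pairs gives \ref{grid:online}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:xos}]
For the upper bound, consider any policy on grid buyers. If buyer $t$ has an open direction, mark the smallest one that attains the maximum in $v_t(A_t)$, and let $S_t$ be the corresponding slab. Otherwise let $S_t=\emptyset$. Each item is allocated at most $k$ times, so for a uniform point $Z\in\Omega$ the welfare satisfies
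\[
\sum_{t=1}^N|A_t\cap S_t|\le\EE_Z\Big[\min\Big\{k,\sum_{t=1}^N\mathbf 1\{Z\in S_t\}\Big\}\Big].
\]
When the marked directions are distinct, the events $\{Z\in S_t\}$ are independent and have probability at most $k/n$. The right-hand side is then at most $k\rho$, and it is at most $k$ in any case. By Lemma~\ref{lem:grid}, the ratio is at most $(\rho+N^2\varepsilon)/(1-\varepsilon)$. We conclude by letting $\varepsilon\to0$.

The lower bound is the standard argument, which we include for completeness. Average an optimal request rule for $n$ buyers over the buyers. This gives a single rule with $\Pr[j\in B_t]\le k/n$ and $\EE[v_t(B_t)]=\LP/n$. Give each buyer all the requested items that still have a copy. An item has a copy at time $t$ with probability at least
\[
\pi_t=\Pr[\Bin(t-1,k/n)<k],
\]
independently of $(v_t,B_t)$. Since $v_t$ is XOS, it dominates a non-negative additive function that agrees with it on $B_t$. Hence $\EE[v_t(A_t)]\ge\pi_t\LP/n$. Finally, $(k/n)\pi_t$ is the probability that trial $t$ is one of the first $k$ successes in a sequence of Bernoulli$(k/n)$ trials. So $(k/n)\sum_{t=1}^N\pi_t=k\rho$, and the expected welfare is at least $\rho\,\LP\ge\rho\,\OPT$.
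\end{proof}

\section{Upper Bound on the Ratio for Subadditive Buyers}\label{sec:UB}

In the classical example for the bound $1/2$, a rare last buyer charges the policy for whatever it has already allocated. We show that a subadditive last buyer can charge strictly more.

\begin{theorem}\label{thm:UB}
The optimal ratio for subadditive buyers is at most $(1-e^{-2})/(2-e^{-2})<0.464$. This holds even if all buyers but the last are i.i.d.\ and XOS.
\end{theorem}

Take $k=1$, $n\ge3$ and the grid $\Omega$ of Section~\ref{sec:xos}, and let $\theta=1-(1-2/n)^n$. Call $U\subseteq\Omega$ \emph{generic} if it is contained in a union of at most $n$ slabs with distinct directions. The useful part of a policy's allocation to $n$ grid buyers is generic with high probability, by Lemma~\ref{lem:grid}\ref{grid:online}.

\begin{lemma}\label{lem:generic}
The following holds:
\begin{enumerate}[itemsep=0pt,label=\normalfont(\roman*)]
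\item If $U$ and $U'$ are generic, then $|U\cup U'|\le\theta$.\label{gen:pair}
\item If $U_1,\ldots,U_r$ are generic and have empty intersection, then $\sum_{i=1}^r|U_i|\le(r-1)\theta$.\label{gen:many}
\end{enumerate}
\end{lemma}

\begin{proof}
The set $U\cup U'$ lies in a union of slabs with $m_a\le2$ slabs in direction $a$, where $\sum_am_a\le2n$. Since $1-1/n\ge(1-2/n)^{1/2}$, the complement of this union has measure
\[
\prod_a(1-m_a/n)\ge\prod_a(1-2/n)^{m_a/2}\ge(1-2/n)^n.
\]
This proves \ref{gen:pair}.

For \ref{gen:many}, fix a point $z$ and an index $i_0$ with $z\notin U_{i_0}$. Map each $i$ with $z\in U_i$ to the pair $(i,i+1)$ if $i<i_0$, and to the pair $(i-1,i)$ if $i>i_0$. This map is injective, and $z$ lies in the union of the two sets of each pair in its image. Averaging over $z$ and using \ref{gen:pair}, we obtain
\[
\sum_{i=1}^r|U_i|\le\sum_{i=1}^{r-1}|U_i\cup U_{i+1}|\le(r-1)\theta.\qedhere
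\]
\end{proof}

Define $g(\emptyset)=0$ and, for every non-empty $A\subseteq\Omega$,
\[
g(A)=\min\Big\{\sum_{i=1}^r\big(\theta-|U_i|\big)\;:\;r\ge1,\ \ U_1,\ldots,U_r\text{ are generic},\ \ A\cap U_1\cap\cdots\cap U_r=\emptyset\Big\}.
\]

\begin{lemma}\label{lem:g}
The function $g$ is a subadditive valuation with $g(\Omega)=\theta$. If $U$ is generic and $A\cap U=\emptyset$, then $g(A)\le\theta-|U|$.
\end{lemma}

\begin{proof}
Each term $\theta-|U_i|$ is non-negative by Lemma~\ref{lem:generic}\ref{gen:pair}. A list of sets that is feasible for $A$ is feasible for every subset of $A$, so $g$ is monotone. Concatenating feasible lists for $A$ and $A'$ gives a feasible list for $A\cup A'$, so $g$ is subadditive. The last statement follows by taking $r=1$, and with $U=\emptyset$ it gives $g(\Omega)\le\theta$. By Lemma~\ref{lem:generic}\ref{gen:many}, every feasible list for $\Omega$ costs at least $r\theta-(r-1)\theta=\theta$.
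\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:UB}]
The instance has $n$ grid buyers followed by a last buyer, whose valuation is $g/\varepsilon$ with probability $\varepsilon$ and zero otherwise. The prophet can give all the items to the last buyer when its valuation is non-zero, and use Lemma~\ref{lem:grid}\ref{grid:prophet} otherwise. Hence $\OPT\ge\theta+(1-\varepsilon)^2$.

Consider any policy. Define the slabs $S_t$ as in the proof of Theorem~\ref{thm:xos}, and let $U=\bigcup_{t\le n}(A_t\cap S_t)$. The sets $A_t$ are disjoint, so the grid buyers have total welfare $|U|$. Given the history, the last buyer has expected value at most $g(\Omega\setminus U)$. If the marked directions are distinct, then $U$ is generic, and Lemma~\ref{lem:g} gives
\[
|U|+g(\Omega\setminus U)\le\theta.
\]
In any case, the left-hand side is at most $1+\theta$. By Lemma~\ref{lem:grid}\ref{grid:online}, the expected welfare is at most $\theta+n^2\varepsilon$. Letting $\varepsilon\to0$, the optimal ratio is at most $\theta/(1+\theta)$. The theorem follows because $\theta\to1-e^{-2}$ as $n\to\infty$.
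\end{proof}

\section{Final Remarks}

We have shown that a constant ratio for subadditive buyers can be achieved efficiently, that this constant cannot be $1/2$, and that the ex-ante guarantee is optimal for i.i.d.\ XOS buyers.

Theorem~\ref{thm:main} was stated for a given arrival order. It extends to a random order that has a known distribution, is independent of the valuations, and is revealed online. Each market then carries its own independent order. Step~2 runs over the buyers who precede $t$ in that order, Step~3 runs over those who follow $t$, and the proofs are unchanged. There are finitely many orders and finitely many deterministic policies. So, by the minimax theorem, a single randomized policy attains $1/4$ for every order fixed in advance, without knowing the order. This last policy need not be efficient. The efficient ratio $(1-\varepsilon)/6$ of Section~\ref{sec:warmup} holds for all orders, including adaptive ones.

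The main open problem is the exact ratio for subadditive buyers, which lies between $1/4$ and $0.464$. In our scheme, one factor of two keeps the item available and the other resolves the competition for it. We do not know whether three coupled runs can suffice. Our policy does not use posted prices, and we leave open whether static item prices can give a constant ratio. Finally, the hard instances have a very large number of items, and it would be interesting to know how much of the Hill--Kertz gain remains when $m$ is polynomial in $n$.

\end{document}
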